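\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\mg}{\mathfrak{m}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries Stevenhagen's conjecture for all integers,\\ with a logarithmic power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koymans and Pagano found the density of the squarefree $d \leq N$ for which the negative Pell equation is soluble. We prove their theorem with error term $O((\log N)^{-c})$, and we remove the hypothesis that $d$ is squarefree, which settles a second conjecture of Stevenhagen. Given any fixed zero-free half-plane for Dedekind zeta functions, such as the one recently announced by Cureton and Thorner, every $c < 1/4$ is admissible. The exponent $1/4$ is the one predicted by Stevenhagen's model.
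\end{abstract}

\section{Introduction}
Let $d$ be a positive integer. The negative Pell equation
\begin{equation}
\label{ePell}
x^2 - dy^2 = -1, \qquad x, y \in \Z,
\end{equation}
can only be soluble if $d$ is divisible neither by $4$ nor by a prime that is $3$ modulo $4$. Let $\mathcal{E}$ be the set of such $d$ and let $\mathcal{D}$ be the set of squarefree $d > 1$ in $\mathcal{E}$. We write $\mathcal{E}^-$ and $\mathcal{D}^-$ for the subsets on which (\ref{ePell}) is soluble, and we append $(N)$ to restrict to $d \leq N$.

Stevenhagen \cite{St1} conjectured that $\mathcal{D}^-$ has density $1 - \alpha$ in $\mathcal{D}$, where
\[
\alpha = \prod_{j \text{ odd}} (1 - 2^{-j}).
\]
Fouvry and Kl\"uners \cite{FK} gave upper and lower bounds, and the lower bound was improved in \cite{CKMP}. Koymans and Pagano \cite{KP} then proved the conjecture by combining the method of Smith \cite{Sm17} with new reciprocity laws.

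Their work leaves two questions open. The first is the rate of convergence. At each fixed level of the $2$-class group, \cite[Theorem 8.1]{KP} saves a small power of $\log\log\log\log N$. For comparison, the final form of Smith's method saves $\exp(-c\sqrt{\log\log\log N})$ in the analogous problem for Selmer coranks \cite[Remark 1.3]{Sm22}.

The second question is what happens when $d$ is not squarefree. Stevenhagen \cite{St2}, see also \cite{BS}, extended his model to quadratic orders. It predicts that $\mathcal{E}^-$ has density $(1 - \alpha)\beta \approx 0.5734$ in $\mathcal{E}$, where
\[
\beta = \prod_{\ell \equiv 1 \bmod 4} \left(1 - \frac{1 - 2^{1 - t(\ell)}}{2\ell(\ell + 1)}\right), \qquad t(\ell) := \mathrm{ord}_2(\ell - 1),
\]
and $\ell$ runs over primes. Our first theorem addresses both questions.

\begin{theorem}
\label{tMain}
There is an absolute constant $c > 0$ such that
\[
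\frac{|\mathcal{D}^-(N)|}{|\mathcal{D}(N)|} = 1 - \alpha + O\left((\log N)^{-c}\right), \qquad
\frac{|\mathcal{E}^-(N)|}{|\mathcal{E}(N)|} = (1 - \alpha)\beta + O\left((\log N)^{-c}\right).
\]
\end{theorem}

For $d$ with $r$ prime factors, Stevenhagen's model gives the probability
\[
\frac{1 - \prod_{j \leq r,\, j \text{ odd}} (1 - 2^{-j})}{1 - 2^{-r}},
\]
which exceeds $1 - \alpha$ by a quantity of order $2^{-r}$. The mean of $2^{-r}$ on $\mathcal{D}(N)$ has order $(\log N)^{-1/4}$, so the model predicts that the true exponent is $1/4$. To reach it we use the following quasi-Riemann hypothesis, for some fixed $0 < \delta \leq 1/2$.
\begin{quote}
(Z) For every Galois extension $E/\Q$ of $2$-power degree, $\zeta_E$ has no zero with real part greater than $1 - \delta$.
\end{quote}

\begin{theorem}
\label{tSharp}
If \textup{(Z)} holds, then both error terms in Theorem \ref{tMain} are
\[
O_\delta\left(\frac{(\log\log N)^{54}}{(\log N)^{1/4}}\right).
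\]
\end{theorem}

The preprint \cite{CT}, which builds on \cite{OAI}, asserts (Z) with $\delta = 1/6000$ for all number fields; see also \cite{FSW, Liu}. Granting that result, Theorem \ref{tSharp} is unconditional. These preprints are very recent and we have not checked them, so we keep the hypothesis visible. Theorem \ref{tMain} does not depend on them. We do not prove a lower bound for the error term, so the optimality of $1/4$ remains a prediction of the model.

We now describe the proof, which does not use the results of \cite{KP}. Fox calculus in one large free pro-$2$ group attaches to every $d$ a $2$-adic lift $M$ of the R\'edei matrix, and $M$ decides whether (\ref{ePell}) is soluble. This description is in the spirit of Morishita's arithmetic Milnor invariants \cite{Mor}. The $k$-th digit of $M$ is a sum of functions of at most $k + 2$ prime factors of $d$, which is a form of Smith's fundamental observation.

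We choose our presentation so that the product of the local relations is exactly $1$ in the free group. Three reciprocity laws then follow by multiplying matrices. The first two correspond to the reflection principles for $\infty$ and for the self-pairing in \cite[Section 5]{KP}. The role of $\chi_{-1}$ and the degeneracy of the relevant spin symbols were discovered there. The third is an arithmetic version of the cyclic symmetry of Milnor invariants. All three hold at individual points, with no vanishing hypotheses.

Cancellation comes from the repeated Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}, which lets us control $\gg \log\log N$ digits. Over function fields, Shen \cite{Shen} has used a common free pro-$2$ group and repeated Cauchy--Schwarz to bound the proportion of central zeros of quadratic $L$-functions by a negative power of the degree of the conductor. That paper extends work of Koymans, Pagano and Shusterman with a saving of the same shape.

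To get an asymptotic formula we have to treat every linear form in the entries of $M$. The governing fields then have degree doubly exponential in $k$, and this is where (Z) is used. For Theorem \ref{tMain} we avoid these fields by one more application of Cauchy--Schwarz, at the cost of the exponent.

\subsection{Notation and conventions}
\begin{itemize}
\item We put $[r] = \{1, \dots, r\}$. The symbol $\EE$ denotes a uniform average.
\item The standard basis vectors are $\e_a$ and the all-ones vector is $\one$. For matrices we put $\langle C, M \rangle = \sum C_{ab} M_{ab}$.
\item The character $\chi_n$ of $\Q(\sqrt{n})$ takes values in $\{\pm 1\}$, and $\kappa$ is the $2$-adic cyclotomic character.
\item Continuous functions on a pro-$2$ group are extended linearly to its completed group ring. Fox derivatives satisfy $\partial(gh) = \partial g + g\,\partial h$.
\item We write a non-square element of $\mathcal{E}$ as $Df^2$ with $D \in \mathcal{D}$. Then $r$ is the number of prime factors of $D$, $P$ is the set of primes dividing $f$ but not $D$, and $m = |P|$.
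\end{itemize}

\section{Preliminaries}
\subsection{A relation among the local relations}
Let $\Sigma$ be a finite set consisting of $2$ and of primes that are $1$ modulo $4$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\Sigma \cup \{\infty\}$. Choose a decomposition group at each $v \in \Sigma \cup \{\infty\}$.

For odd $p$ let $\sigma_p$ generate inertia and let $\varphi_p$ be a Frobenius element. Let $\varphi_\infty$ be complex conjugation. The local relations are the words
\[
\rho_p = \varphi_p \sigma_p \varphi_p^{-1} \sigma_p^{-p}, \qquad \rho_\infty = \varphi_\infty^2.
\]
The maximal pro-$2$ quotient of $G_{\Q_2}$ has generators $\sigma_{-1}, \sigma_2, \varphi_2$ dual to $\chi_{-1}, \chi_2, \chi_5$, where the first two generate inertia as a normal subgroup. It has one relation $\rho_2$, which lies in the normal closure of the letters $\sigma_{-1}, \sigma_2$. By \cite[Proposition 3.9.13]{NSW} and the values of the Hilbert symbol,
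\begin{equation}
\label{eRho2}
\rho_2 \equiv \sigma_{-1}^2 [\varphi_2, \sigma_2]
\end{equation}
modulo the third term of the lower $2$-central series. By Kummer theory, a local cocycle with values in $\Z_2(1)$ can take arbitrary values on the three generators. Hence
\begin{equation}
\label{eKappa}
\kappa(\partial \rho_2/\partial g) = 0 \quad \text{for } g \in \{\sigma_{-1}, \sigma_2, \varphi_2\}.
\end{equation}

The $\sigma_q$ with $q \in \Sigma \cup \{-1\}$ generate $G$ minimally. Let $F$ be the free pro-$2$ group on these symbols, write $G = F/R$ and put $\partial_q = \partial/\partial \sigma_q$. Once the $\varphi_v$ are lifted to $F$, each $\rho_v$ is an element of $R$. Put $R_1 = R$ and $R_{j + 1} = R_j^2 [R_j, F]$.

The group $H^2(G, \FF_2)$ is dual to $R_1/R_2$. It injects into the Brauer group of $\Q$, because the ring of $\Sigma$-integers has trivial class group. So class field theory shows that, for any lifts, the $\rho_v$ generate $R$ as a normal subgroup and their product lies in $R_2$.

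\begin{prop}
\label{pExact}
There are lifts $\varphi_v \in F$ and units $u_v \in \Z_2^\times$ such that
\begin{equation}
\label{eProduct}
\prod_{v \in \Sigma \cup \{\infty\}} \rho_v^{u_v} = 1 \quad \text{in } F,
\end{equation}
the product being taken in increasing order.
\end{prop}

\begin{proof}
Start from arbitrary lifts and $u_v = 1$. Suppose that the product lies in $R_{j + 1}$ for some $j \geq 1$. Since $R$ is contained in the Frattini subgroup of $F$, we have $[R, R_j] \subseteq R_{j + 2}$. For $y \in R_j$ and $p \in \Sigma$, consider the changes
\[
\varphi_p \mapsto y\varphi_p, \qquad \varphi_\infty \mapsto y\varphi_\infty, \qquad u_v \mapsto u_v + 2^j.
\]
Modulo $R_{j + 2}$ they multiply the product by, respectively,
\[
[y, \sigma_p], \qquad y^2 [y, \varphi_\infty], \qquad \rho_v^{2^j}.
\]
For $p = 2$ this uses (\ref{eRho2}).

We claim that these elements generate $R_{j + 1}/R_{j + 2}$. The $\sigma_p$ and $\varphi_\infty$ generate $F$, so modulo the first two kinds this group is generated by squares of elements of $R_j$. Squaring is a homomorphism $R_j/R_{j + 1} \to R_{j + 1}/R_{j + 2}$. For $j = 1$ its source is generated by the $\rho_v$. For $j > 1$ it carries the three kinds of elements at stage $j - 1$ to the three kinds at stage $j$. The claim follows by induction.

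We can therefore move the product into $R_{j + 2}$. The successive changes converge.
\end{proof}

We fix such lifts and units, and we view characters of $G$ as characters of $F$.

\subsection{A $2$-adic R\'edei matrix}
Suppose that all prime factors of $Df$ lie in $\Sigma$. Define an $r \times (r + m)$ matrix $M = (M_0 \mid M_1)$ over $\Z_2$ by
\[
M_{pq} = \tfrac{1}{2} u_p\, \chi_D(\partial_q \rho_p) \qquad (p \mid D,\ q \mid Df),
\]
where the columns of $M_1$ are indexed by $P$. Let $M'$ be the $r \times r$ matrix defined like $M_0$, with $\kappa\chi_D$ in place of $\chi_D$. The chain rule gives
\begin{equation}
\label{eEntry}
M_{pq} = u_p'\, \chi_D(\partial_q \varphi_p) + \delta_{pq} c_p.
\end{equation}
Here $u_p'$ is a unit, equal to $u_p$ for odd $p$, and $u_p', c_p$ depend only on $p$ and $\chi_D(\varphi_p)$. For odd $p$ we have $c_p = u_p(\chi_D(\varphi_p) - 1)/2$. The same statements hold for $M'$ and $\kappa\chi_D$.

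Put $\jj = (\one, 0) \in \Z_2^{r + m}$. The identity $\rho_p - 1 = \sum_q \partial_q\rho_p \cdot (\sigma_q - 1)$ gives $M\jj = 0$. We write $\bar{M} = (A \mid B)$ for the reduction of $M$ modulo $2$. By (\ref{eEntry}) its off-diagonal entries are the Kronecker symbols $(q/p)$, written additively. So $A$ is the R\'edei matrix of $D$, and it is symmetric. A prime $\ell \in P$ splits in $\Q(\sqrt{D})$ if and only if its column in $B$ has sum zero. Let $P^+$ be the set of these primes.

\begin{prop}
\label{pCriterion}
We have $Df^2 \in \mathcal{E}^-$ if and only if there is $\mathbf{u} \in \Z_2^r$ such that
\begin{equation}
\label{eCriterion}
\mathbf{u} \equiv \one \bmod 2, \qquad \mathbf{u}^\top M_0 = 0, \qquad \mathbf{u}^\top M\e_\ell \equiv 2^{t(\ell) - 1} \bmod 2^{t(\ell)} \ \text{ for all } \ell \in P^+.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal{O}$ be the maximal order of $\Q(\sqrt{D})$ and let $\varepsilon$ be a unit of norm $-1$. We ask whether an odd power of $\varepsilon$ lies in $\Z[f\sqrt{D}]$. The prime $2$ and the primes dividing $D$ impose no condition, because the corresponding local unit indices are odd. For the same reason the exponents of the primes in $f$ are irrelevant. If $\ell \in P$ is inert, then $\varepsilon^{(\ell + 1)/2}$ is a square root of $-1$ modulo $\ell$. It lies in $\FF_\ell$ and $(\ell + 1)/2$ is odd, so again there is no condition. Thus we need a unit $\varepsilon$ of norm $-1$ such that $\varepsilon/\bar{\varepsilon}$ has odd order modulo every $\ell \in P^+$.

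Let $\mathcal{C}$ be the $2$-part of the narrow ring class group of conductor $\prod_{\ell \in P^+} \ell$. The exact sequence
\[
\mathcal{O}^\times \to \{\pm 1\} \times \prod_{\ell \in P^+} \FF_\ell^\times \otimes \Z_2 \to \mathcal{C}
\]
shows that such a unit exists if and only if the Frobenius class $F_\infty$ of a real place vanishes in $\mathcal{C}$. The class field of $\mathcal{C}$ is the largest abelian $2$-extension of $\Q(\sqrt{D})$ that is unramified outside $P^+ \cup \{\infty\}$ and generalized dihedral over $\Q$.

Let $F$ act on $\Z_2^{r + |P^+|}$ as follows. For $p \mid D$, $\sigma_p$ is the reflection $y \mapsto \e_p - y$. For $\ell \in P^+$, $\sigma_\ell$ is translation by $\e_\ell$. The other generators act trivially. Then $\rho_p^{u_p}$ is translation by $2M_p$ for $p \mid D$, where $M_p$ is the $p$-th row of $M$ with the inert columns omitted. For $\ell \in P^+$, $\rho_\ell$ is translation by $(1 - \ell)\e_\ell$. The other finite places give the identity, and $\rho_\infty$ is redundant by (\ref{eProduct}).

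For $p \mid D$, one of $\varphi_p$ and $\varphi_p\sigma_p$ is a translation, and $M_p$ is an odd multiple of it. For $p = 2$ this follows from (\ref{eRho2}). Modulo the relations, the decomposition group at $p$ is therefore abelian with inertia group of order $2$. Hence the quotient of the image of $F$ by the relations cuts out a subfield of the class field. Conversely, the Galois group of the class field over $\Q$ visibly factors through this quotient.

So $\mathcal{C}$ is the group of translations in the image of $F$, modulo all $2M_p$ and $(\ell - 1)\e_\ell$, and $M_p$ is the class of the prime above $p$. Artin reciprocity for $\sqrt{D}$ gives
\[
F_\infty = \sum_{p \mid D} M_p + \sum_{\ell \in P^+} \frac{\ell - 1}{2} \e_\ell.
\]
This vanishes in $\mathcal{C}$ exactly when (\ref{eCriterion}) has a solution.
\end{proof}

\section{Reflection principles}
\label{sReflection}
In this section $f$ is fixed and $D = x_1 \cdots x_r$ with $x_1 < \dots < x_r$. We fix $S \subseteq [r]$ of size $s \geq 2$. For $a \in S$ the prime $x_a$ varies in a set $X_a \subseteq \Sigma$ of odd primes not dividing $f$, in such a way that the order of the primes never changes. The other $x_a$ are fixed. We regard $M$ as a function on $X_S = \prod_{a \in S} X_a$ and index its columns by $[r] \sqcup P$. We put $z = \max S$ and $T = S - \{z\}$.

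\subsection{Cells}
We need three expansions of elements of $F$.

First, put $\varepsilon_i = (1 - \chi_{x_i})/2$ and $\varepsilon_0 = (1 - \chi_{-1})/2$. Let $v \in \{2, \infty, x_1, \dots, x_r\}$ and $q \mid Df$, and let $U$ be the set of $i \in S$ with $x_i \notin \{v, q\}$. Writing $\chi_D = \chi' \prod_{i \in U} \chi_{x_i}$, we have
\begin{equation}
\label{eExpand}
\chi_D(\partial_q \varphi_v) = \sum_{U' \subseteq U} (-2)^{|U'|} \Big(\chi' \prod_{i \in U'} \varepsilon_i\Big)(\partial_q \varphi_v),
\end{equation}
and likewise for $\kappa\chi_D$.

Second, take the free associative $\FF_2$-algebra on letters $\tau_i$ with $i \in S \cup \{0\}$, modulo all words with a repeated letter. For disjoint sets $U_1, \dots, U_j$ of indices, let $[U_1 | \cdots | U_j]$ be the linear form that is $1$ on the words $w_1 \cdots w_j$ in which $w_i$ has letter set $U_i$, and $0$ on all other words. The common kernel of these forms with $j \leq 6$ is a two-sided ideal. Let $\mathcal{A}$ be the quotient. It is graded by letter sets and has dimension at most $7^{s + 1}$.

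Define $\mg_x \colon F \to \mathcal{A}^\times$ by $\sigma_{x_a} \mapsto 1 + \tau_a$ for $a \in S$ and $\sigma_{-1} \mapsto 1 + \tau_0$, the other generators mapping to $1$. For distinct $a, b \in S$ and $U = S - \{a, b\}$ put
\[
\mu_{ab} = [U | b](\mg_x \varphi_{x_a}), \qquad \nu_{ab} = [U \cup \{0\} | b](\mg_x \varphi_{x_a}).
\]
Equivalently, these are the values modulo $2$ of $\prod_{i \in U} \varepsilon_i$ and $\varepsilon_0 \prod_{i \in U} \varepsilon_i$ at $\partial_{x_b} \varphi_{x_a}$. Let $\omega_a$ be the value modulo $2$ of $\prod_{i \in S - \{a\}} \varepsilon_i$ at $\partial_{x_a} \varphi_{x_a}$. We extend $\mu$, $\nu$ and $\omega$ by zero to all other indices. They do not depend on the primes outside $S$.

Third, let $a \in S$, let $b = \min(S - \{a\})$ and consider the commutative ring
\[
\Lambda_a = \FF_2[\tau_i : i \in S - \{a\}]/(\tau_b^3,\ \tau_i^2 \text{ for } i \neq b).
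\]
Define $\psi_a \colon F \to \Lambda_a^\times$ by $\sigma_{x_i} \mapsto 1 + \tau_i$ for $i \in S - \{a\}$, the other generators mapping to $1$. If $S = \{b, z\}$, we write $\eta$ for the coefficient of $\tau_b^2$ in $\psi_z(\varphi_{x_z})$.

\begin{mydef}
Consider the following functions on $X_S$, for all $a \in S$ and all $v, q$ as above:
\begin{itemize}
\item $\chi_{x_a}(\varphi_{x_a})$, and the residues of $x_a$ and $u_{x_a}$ modulo $2^{s + 1}$;
\item the terms of \textup{(\ref{eExpand})} modulo $2^s$, for $\chi_D$ and for $\kappa\chi_D$;
\item the graded components of $\mg_x(\varphi_v)$;
\item the coefficients of $\psi_a(\varphi_v)$ and $\psi_a(\partial_{x_a} \varphi_v)$.
\end{itemize}
Each involves only the coordinates named by the place, by the derivative, and by the set $U'$, the letter set or the monomial. List those that omit at least one coordinate in $S$. A \emph{cell} is a fibre of this list.
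\end{mydef}

There are $\exp(O(7^s (r + m)^2))$ cells. We call a quantity \emph{constant} if it is determined by the cell and by $\bar{M}$. We write $Q \sim Q' \bmod 2^j$ if $Q - Q'$ is constant modulo $2^j$. If $s \geq 3$, then the cell determines $\bar{M}$. If $S = \{b, z\}$, then the cell and $\mu_{zb} = A_{zb}$ determine $\bar{M}$.

The left side of (\ref{eExpand}) is constant modulo $2^{|U|}$. Since $\kappa \equiv 1 + 2\varepsilon_0 \bmod 4$, equation (\ref{eEntry}) gives
\begin{equation}
\label{eTop}
M \sim 2^{s - 2}\mu \bmod 2^{s - 1}, \qquad M' \sim M_0 + 2^{s - 1}\nu \bmod 2^s, \qquad M_{aa} \sim 2^{s - 1}\omega_a \bmod 2^s.
\end{equation}
In particular $\mu\one \sim 0$. Applying $\chi_D \circ \partial_q$ to (\ref{eProduct}), we also obtain
\begin{equation}
\label{eColumn}
\one^\top M\e_q \sim -u_\infty\, \chi_D(\partial_q \varphi_\infty) \bmod 2^s.
\end{equation}
For $q \in P$ the right side is constant modulo $2^s$.

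\subsection{The reflection principle for symmetric forms}
\begin{lemma}
\label{lTranspose}
We have $M_0^\top \sim M_0 + 2^{s - 1}(\nu + \mu^\top A + A\mu) \bmod 2^s$. In particular $\mu^\top \sim \mu$.
\end{lemma}

\begin{proof}
Fix $\mathbf{a}, \mathbf{b} \in \Z_2^r$, with coordinates $a_p, b_p$ for $p \mid D$. Define a representation $g \mapsto (g_{ij})$ of $F$ by
\[
\sigma_p \mapsto \begin{pmatrix} \kappa(\sigma_p) & b_p & -a_pb_p/2 \\ 0 & -1 & a_p \\ 0 & 0 & 1 \end{pmatrix} \quad \text{for } p \mid D,
\]
and by $\sigma \mapsto \mathrm{diag}(\kappa(\sigma), 1, 1)$ for the other generators. Then
\[
g_{23} = \sum_{q \mid D} \chi_D(\partial_q g) a_q, \qquad \chi_D(g) g_{12} = -\sum_{q \mid D} \kappa\chi_D(\partial_q g) b_q.
\]
Each $\rho_v^{u_v}$ is unipotent, and it is trivial for $v \nmid 2D\infty$. Its $(1, 2)$ and $(2, 3)$ entries are even and constant modulo $2^{s - 1}$. A product of two such entries is constant modulo $2^s$. So (\ref{eProduct}) gives
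\begin{equation}
\label{eCorner}
\sum_v (\rho_v^{u_v})_{13} \sim 0 \bmod 2^s.
\end{equation}

Let $p \mid D$ be odd. The images of $\sigma_p$ and $\rho_p^{u_p}\sigma_p$ are involutions with diagonal $(1, -1, 1)$. The corner entry of such an involution is $-g_{12}g_{23}/2$. The second involution has entries $g_{23} = a_p + 2(M_0\mathbf{a})_p$ and $g_{12} = b_p + 2(M'\mathbf{b})_p$. Multiplying the two involutions, we find
\begin{equation}
\label{eLocal}
(\rho_p^{u_p})_{13} = a_p (M'\mathbf{b})_p - (M_0\mathbf{a})_p b_p - 2(M_0\mathbf{a})_p (M'\mathbf{b})_p.
\end{equation}

For $v \in \{2, \infty\}$ the entries $(\varphi_v)_{12}$ and $(\varphi_v)_{23}$ are constant modulo $2^{s - 1}$. For $v = \infty$ they are even, because the fields $\Q(\sqrt{q})$ are real. Their product is $(\rho_\infty)_{13}$, so $\infty$ contributes a constant to (\ref{eCorner}).

By (\ref{eKappa}), $(\rho_2)_{13}$ is a combination of the products $g_{12}g'_{23}$ with $g, g' \in \{\sigma_2, \varphi_2\}$, with constant coefficients. By (\ref{eRho2}) the coefficient is odd exactly when $g \neq g'$. So the place $2$ contributes a constant if $D$ is odd. If $D$ is even, it contributes $a_2(\varphi_2)_{12} + b_2(\varphi_2)_{23}$ plus a constant. By (\ref{eEntry}) this agrees modulo $2^s$, up to a constant, with the right side of (\ref{eLocal}) for $p = 2$.

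Thus $M' - M_0^\top - 2M_0^\top M' \sim 0 \bmod 2^s$, and the lemma follows from (\ref{eTop}).
\end{proof}

\begin{theorem}
\label{tSymmetric}
Let $C = (C_0 \mid \one\lambda^\top)$ be an integer matrix. Suppose that $C_0$ is symmetric and that all columns of $AC_0$ are equal in $\FF_2^r$. Then
\[
\langle C, M \rangle \sim 2^{s - 1}\Big(\sum_{a > b} C_{ab}(\mu_{ab} + \nu_{ab}) + \sum_a C_{aa}\big(\omega_a + (A\mu)_{aa}\big)\Big) \bmod 2^s,
\]
where $a$ and $b$ run over $S$.
\end{theorem}

\begin{proof}
The columns in $P$ contribute a constant by (\ref{eColumn}). Put $\tilde{M} = M_0 + 2^{s - 1}A\mu$. If $AC_0 = y\one^\top$, then $\langle C_0, A\mu \rangle = y^\top\mu\one$ is constant. So we may replace $M_0$ by $\tilde{M}$. Lemma \ref{lTranspose} says that $\tilde{M}^\top \sim \tilde{M} + 2^{s - 1}\nu \bmod 2^s$. Together with (\ref{eTop}) this gives
\[
\tilde{M}_{ab} + \tilde{M}_{ba} \sim 2^{s - 1}(\mu_{ab} + \nu_{ab}), \qquad \tilde{M}_{aa} \sim 2^{s - 1}\big(\omega_a + (A\mu)_{aa}\big)
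\]
modulo $2^s$, for all distinct $a, b \in [r]$. The right sides vanish unless the indices lie in $S$.
\end{proof}

\subsection{The diagonal entries}
\begin{theorem}
\label{tSpin}
If $s \geq 3$, then $\omega_a$ is determined by the cell and by $(\mu_{ab})_{b \in S}$. If $S = \{b, z\}$, then $\omega_z \sim \eta + \nu_{zb}$ and $\omega_b \sim \eta$.
\end{theorem}

\begin{proof}
Let $y \mapsto \bar{y}$ be the involution of $\Lambda_a$ that inverts each $1 + \tau_i$. Let $\tau$ be the product of all the $\tau_i$ in $\Lambda_a$ and put $\varpi = \tau_b\tau$. The maximal ideal $\mathfrak{n}$ kills $\varpi$. Since $\bar{\tau}_b = \tau_b + \tau_b^2$, the coefficient of $\varpi$ in $y + \bar{y}$ equals the coefficient of $\tau$ in $y$.

Represent $F$ over $\Lambda_a$ by
\[
\sigma_{x_a} \mapsto \begin{pmatrix} 1 & 1 & 0 \\ 0 & 1 & 1 \\ 0 & 0 & 1 \end{pmatrix}, \qquad \sigma_{x_i} \mapsto \mathrm{diag}(1, 1 + \tau_i, 1) \quad (i \in S - \{a\}),
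\]
the other generators mapping to $1$. Then $g_{23} = \psi_a(\partial_{x_a} g)$ and $g_{12} = \psi_a(g)\overline{g_{23}}$. The displayed matrices have order dividing $4$, and our primes are $1$ modulo $4$. So we may replace $\sigma_p^{-p}$ by $\sigma_p^{-1}$ in $\rho_p$.

Write $y_i$ for the $(2, 3)$ entry of $\varphi_{x_i}$ and $y_\infty$ for that of $\varphi_\infty$. Put $w = \psi_a(\varphi_{x_a})$ and $w_\infty = \psi_a(\varphi_\infty)$. Note that $y_\infty \in \mathfrak{n}$ and $w_\infty \in \{1, 1 + \tau_b^2\}$. Matrix multiplication gives $(\rho_v)_{23} = r_v$ and $(\rho_v)_{12} = \bar{r}_v$, with the following values.
\[
\begin{array}{c|c|c}
v & r_v & (\rho_v)_{13} \\ \hline
x_a & 1 + w & 1 + \bar{w} + \bar{w}y_a + w\bar{y}_a \\
x_i \ (i \in S - \{a\}) & \tau_iy_i & \tau_iy_i\bar{y}_i \\
\infty & (1 + w_\infty)y_\infty & w_\infty y_\infty\bar{y}_\infty
\end{array}
\]
All other $\rho_v$, including $\rho_2$, map to $1$. Hence (\ref{eProduct}) yields
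\begin{equation}
\label{eSpin}
\bar{w}y_a + w\bar{y}_a = 1 + \bar{w} + \sum_{i \neq a} \tau_iy_i\bar{y}_i + w_\infty y_\infty\bar{y}_\infty + \sum_v \binom{u_v}{2}\bar{r}_vr_v + \sum_{v < v'} \bar{r}_vr_{v'}.
\end{equation}

Let $s \geq 3$. Then $w$ and $w_\infty$ are constant, and the coefficient of $\varpi$ on the left is $\omega_a$ plus a constant. Take two points of a cell with the same $\mu_{ia}$ for all $i$. We show that the right side is the same at both points.

For $i \neq a$, the change $\Delta_i$ in $y_i$ lies in $\mathfrak{n} \cdot \prod_{j \neq a, i} \tau_j$. So $\tau_i\Delta_i = \tau_i\bar{\Delta}_i \in \{0, \varpi\}$. As $y_i + \bar{y}_i \in \mathfrak{n}$, the term $\tau_iy_i\bar{y}_i$ does not change. The change $\Delta_\infty$ in $y_\infty$ is a multiple of $\tau$. So $\Delta_\infty\bar{y}_\infty = \bar{\Delta}_\infty y_\infty$ and $\Delta_\infty\bar{\Delta}_\infty = 0$, and $y_\infty\bar{y}_\infty$ does not change. Finally, each $r_v$ lies in $\mathfrak{n}$ and changes by a multiple of $\varpi$. This proves the first assertion, since $\mu_{ia} \sim \mu_{ai}$.

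Now let $S = \{b, z\}$ and $a = z$. The coefficient of $\tau_b$ in each $r_v$ is constant, and that in $y_b\bar{y}_b$ is zero. Comparing coefficients of $\tau_b^2$ in (\ref{eSpin}) gives $\omega_z \sim \eta + \omega_\infty$, where $\omega_\infty$ is the coefficient of $\tau_b$ in $y_\infty$. By (\ref{eColumn}) and Lemma \ref{lTranspose},
\[
2\omega_\infty \sim (M_0^\top\one)_z \sim 2\nu_{zb} \bmod 4.
\]
Hence $\omega_z \sim \eta + \nu_{zb}$. Theorem \ref{tSymmetric} with $C = \one\jj^\top$ gives $\nu_{zb} + \omega_z + \omega_b \sim 0$.
\end{proof}

\subsection{Cyclic reciprocity}
We now express every combination of the $\mu_{ab}$ and $\nu_{ab}$ through the Frobenius element of the largest variable.

\begin{mydef}
A \emph{top form} is a linear form $\Psi$ on $\mathcal{A}$ supported on the letter sets $T$ and $T \cup \{0\}$. It is \emph{non-degenerate} if there is an iterated Lie bracket $\mathfrak{l}$ of at least two distinct letters with $\Psi(\mathfrak{l}) = 1$ and $\Psi(\mathfrak{l}\tau_0) = 0$. It is \emph{simple} if it is a combination of forms $[U | b]$ with $b \in T$.
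\end{mydef}

\begin{theorem}
\label{tCyclic}
Let $s \geq 3$ and let $\Gamma, C$ be symmetric $S \times S$ matrices over $\FF_2$. There is a top form $\Psi$ such that
\begin{equation}
\label{eCyclic}
\sum_{a > b} (\Gamma_{ab}\mu_{ab} + C_{ab}\nu_{ab}) \sim \Psi(\mg_x\varphi_{x_z}).
\end{equation}
It is non-degenerate in each of the following cases, where $a, a', b, b' \in S$ are distinct:
\begin{enumerate}
\item[(i)] $C_{ab} \neq C_{a'b}$ for some $a, a', b$;
\item[(ii)] $C = 0$ and $\Gamma_{ab} + \Gamma_{ab'} + \Gamma_{a'b} + \Gamma_{a'b'} = 1$ for some $a, a', b, b'$;
\item[(iii)] $C = 0$, $S = \{a, b, b'\}$ and $\Gamma_{ab} + \Gamma_{ab'} + \Gamma_{bb'} = 1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Compare two points of a cell. Modulo words containing $\tau_a$, the element $\phi = \mg_x(\varphi_{x_a})$ changes by some $\Delta_a$ whose words contain all of $S - \{a\}$. The word $\tau_0$ does not occur in $\phi$, since $x_a \equiv 1 \bmod 4$. So $\mg_x(\rho_{x_a}) = 1 + \tau_a + \phi\tau_a\phi^{-1}$ changes by $[\tau_a, \Delta_a]$.

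The changes in $\mg_x(\varphi_2)$ and $\mg_x(\varphi_\infty)$ involve only words containing all of $S$. Hence the changes in $\mg_x(\rho_2)$ and $\mg_x(\rho_\infty)$ lie in $[\tau_0, \mathcal{A}]$. No $\mg_x(\rho_v)$ has linear terms, so (\ref{eProduct}) gives
\begin{equation}
\label{eCommutators}
\sum_{a \in S} [\tau_a, \Delta_a] \in [\tau_0, \mathcal{A}].
\end{equation}

For $a > b$ in $S$, give the ordered pair $(b, a)$ the weight $\Gamma_{ab}$ in words with letter set $S$, and the weight $C_{ab}$ in words with letter set $S \cup \{0\}$. All other weights are zero. Let $\Xi(w)$ be the total weight of the pairs of consecutive letters in the final segment of $w$ that begins with $\tau_z$. For a word $w$ without $\tau_z$, let $\Psi(w)$ be the total weight of the cyclically consecutive pairs in $\tau_zw$. Both forms are defined on $\mathcal{A}$.

For $a \neq z$, the value $\Xi([\tau_a, w])$ is the weight of the last pair in $w\tau_a$. In particular it vanishes for $a = 0$. For $a = z$ the value is that weight plus $\Psi(w)$. Applying $\Xi$ to (\ref{eCommutators}) proves (\ref{eCyclic}).

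A trivalent tree with leaf set $S$ or $S \cup \{0\}$, rooted at $z$, defines a bracket $\mathfrak{l}$. The words of $\tau_z\mathfrak{l}$ list the leaves in the various planar embeddings of the tree. The number of embeddings in which the leaf $j$ directly follows the leaf $i$ is $2^n$, where $n$ counts the internal vertices off the path from $i$ to $j$. So only the pairs whose path meets every internal vertex contribute to $\Psi(\mathfrak{l})$.

In case (iii) take the tree with three leaves. In the other cases take a tree whose internal vertices form a path, with the leaves $a, a'$ at one end. At the other end put $b, 0$ in case (i) and $b, b'$ in case (ii). Each time $\Psi(\mathfrak{l}) = 1$ and $\Psi(\mathfrak{l}\tau_0) = 0$.
\end{proof}

\section{Equidistribution of the R\'edei matrix}
From now on $N$ is large, $L = \log\log N$, and $\Sigma$ is the set of all primes up to $N$ that are not $3$ modulo $4$. We fix an odd $f \in \mathcal{E}$ with $f \leq \log N$, so that $m = o(L)$. We put $H = L^{30}$ when (Z) is assumed, in which case implied constants may depend on $\delta$. Otherwise we put $H = e^{L/100}$.

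\subsection{Boxes}
Call a prime \emph{small} if it is at most $\exp(L^{10})$. Divide the larger numbers into consecutive intervals $(Y, (1 + 1/\log N)Y]$.

\begin{mydef}
A \emph{box} is a product $X = X_1 \times \dots \times X_r$ of disjoint sets in increasing order, with $1 \leq r \leq 10L$ and $x_1 \cdots x_r \leq N$ for all $x \in X$. Each $X_a$ is either a single small prime in $\Sigma$ or the set of all primes $1$ modulo $4$ in one of the intervals. Put $Y_a = \min X_a$. An index $a$ is \emph{large} if $\log Y_a \geq H$, and $r_0$ is the number of indices that are not large.
\end{mydef}

The prime number theorem gives $|X_a| \gg Y_a(\log N)^{-2}$ for the intervals. The set $P$ is constant on a box. Boxes are disjoint subsets of $\mathcal{D}(N)$. An element outside all boxes has more than $10L$ prime factors, or has two prime factors in one interval, or exceeds $N(1 + 1/\log N)^{-10L}$. There are $O(NL/\log N)$ such integers up to $N$, while $|\mathcal{D}(N)| \asymp N/\sqrt{\log N}$.

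Call a real primitive Dirichlet character \emph{exceptional} if its conductor $q_0$ is at most $\exp(L^{12})$ and its $L$-function has a real zero greater than $1 - H^{-1/2}$. Under (Z) there is none. Otherwise there is at most one by the Landau--Page theorem, and $q_0 \gg H^{1/2}$. We then discard the boxes for which the odd part of $q_0$ divides $f$ times the product of the small primes of the box. This removes a proportion $O(fH^{-1/2})$ of $\mathcal{D}(N)$.

To sum over boxes we use the following consequence of \cite[Theorem 01]{HT}. If $0 \leq w(p) \leq 4$ for all $p$, then
\begin{equation}
\label{eMean}
\EE_{D \in \mathcal{D}(N)} \prod_{p \mid D} w(p) \ll \exp\Big(\sum_{p \in \Sigma} \frac{w(p) - 1}{p}\Big).
\end{equation}

\subsection{Legendre symbols}
\begin{lemma}
\label{lLegendre}
Let $x$ be uniform in a box, and let $x'$ be obtained by resampling the coordinates in a set $J$ of large indices. Consider the entries above the diagonal of $\bar{M}(x)$ that have a large index, and those of $\bar{M}(x')$ that have an index in $J$. Up to $O(\exp(-L^5))$ in total variation, they are uniform, mutually independent, and independent of the other entries above the diagonal of $\bar{M}(x)$.
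\end{lemma}

\begin{proof}
There are $O(L^2)$ entries. So it is enough to bound by $\exp(-L^9)$ the mean of any product of distinct symbols in which a large variable $p$ occurs.

Suppose that the product contains $(p/q)$ for a variable $q$ that is not small. Fix all other variables and use the large sieve bound
\[
\sum_{p \leq Y} \sum_{q \leq Y'} a_pb_q \Big(\frac{p}{q}\Big) \ll YY' \min(Y, Y')^{-1/5}
\]
for bounded coefficients on odd primes, see \cite[Proposition 6.6]{Sm17}. Otherwise the product depends on $p$ only through $(n/p)$, where $n > 1$ is a product of distinct small primes dividing $Df$. Neither $\chi_n$ nor $\chi_{-n}$ is exceptional, and the prime number theorem for these characters gives the bound.
\end{proof}

Put $V = \ker A$. Let $\tilde{W}$ be the right kernel of $\bar{M}$ and let $W \supseteq V$ be its projection to $\FF_2^r$. A non-empty set $I \subseteq [r]$ is \emph{generic} for $\bar{M}$ if every vector in $\tilde{W} - \{0, \jj\}$ has at least three zeros and at least three ones among its coordinates in $I$.

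\begin{prop}
\label{pRedei}
The following hold on each box.
\begin{enumerate}
\item[(a)] Up to $O(2^{3r_0 - r})$ in total variation, $\dim V - 1$ has the law $\pi(n) = \alpha\prod_{i = 1}^n (2^i - 1)^{-1}$, and $P^+$ is an independent uniform subset of $P$.
\item[(b)] A given set $I$ fails to be generic with probability $O(r^2 2^{m + r_0 - |I|})$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lLegendre} we may treat the entries with a large index as independent and uniform.

For (a) we may assume that $r > r_0$. Then the assertion about $P^+$ is clear. Delete the last row and column of $A$. The result has corank $\dim V - 1$, and it arises from its $r_0 \times r_0$ corner by adding $r - r_0 - 1$ uniform symmetric borders. A border changes the corank from $n$ to $n - 1$, $n$, $n + 1$ with probabilities $1 - 2^{-n}$, $2^{-n - 1}$, $2^{-n - 1}$. If $\pi_j^n$ is the law after $j$ steps starting from $n$, then
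\[
\pi_{j + 1}^n = (1 - 2^{-n})\pi_j^{n - 1} + 2^{-n - 1}(\pi_j^n + \pi_j^{n + 1}).
\]
The formula of MacWilliams \cite{Mac} for the number of symmetric matrices of given rank shows that $\pi_j^0(n) = \pi(n)(1 + O(2^{n - j}))$. Hence $\|\pi_j^0 - \pi\| \ll 2^{-j}$. Solving the recursion for $\pi_j^{n + 1}$ gives the same bound for the starting values $n \leq 3$. Induction on $j$ now yields $\|\pi_j^n - \pi\| \ll 4^n2^{-j}$ for all $n$, because $\frac{1}{4} + 5 \cdot 2^{-n - 1} \leq \frac{1}{2}$ for $n \geq 4$. This proves (a).

For (b), take $(w, \lambda) \notin \{0, \jj\}$. We claim that it lies in $\tilde{W}$ with probability at most $2^{1 + r_0 - r}$. If $\lambda \neq 0$, then the large coordinates of $B\lambda$ are uniform and independent of $A$. If $\lambda = 0$, then $w$ is not constant, and $(Aw)_a$ is the sum of the $A_{ab}$ with $w_b \neq w_a$. Choose a rooted spanning tree in the complete bipartite graph defined by $w$. Every large vertex other than the root has a uniform edge to its parent. So the coordinates of $Aw$ at these vertices are uniform and independent, which proves the claim. There are $O(r^2 2^{r + m - |I|})$ vectors to exclude.
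\end{proof}

\section{Equidistribution of the higher symbols}
Let $X$ be a box, and let $S, s, T, z$ be as in Section \ref{sReflection}. We call $S$ \emph{admissible} if $\log Y_a \geq 16^sL^{30}$ for all $a \in S$. When (Z) is not assumed, we require in addition that
\[
s \leq \epsilon_0L, \qquad \log Y_a \leq e^{0.3L} \text{ for } a \in T, \qquad \log Y_z \geq e^{0.7L},
\]
where $\epsilon_0 > 0$ is a small absolute constant.

\begin{theorem}
\label{tCancel}
The decomposition groups can be chosen so that the following holds for all boxes and all admissible $S$. Let $\mathcal{Z} = \bigcap_{a \in S} \mathcal{Z}_a \subseteq X_S$, where membership of $\mathcal{Z}_a$ does not depend on $x_a$. Let $\Psi$ be a top form, which is simple unless \textup{(Z)} is assumed. Suppose either that $j = 0$ and $\Psi$ is non-degenerate, or that $j = 1$ and $s = 2$. Then
\[
\Big|\EE_{x \in X_S} 1_{\mathcal{Z}}(x)(-1)^{\Psi(\mg_x\varphi_{x_z}) + j\eta}\Big| \leq \exp(-8^sL^{20}).
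\]
\end{theorem}

\begin{proof}
We delete the letter $\tau_z$, so that $\mg_x$ becomes a homomorphism $\mg_y$ depending only on $y \in X_T$. For odd $p$ let $\vartheta_p$ be the character of $G$ that sends $\sigma_p$ to $\sqrt{-1}$ and the other generators to $1$. If $j = 1$, then $(-1)^\eta$ is a combination of $\vartheta_y(\varphi_{x_z})^{\pm 1}$ with coefficients of absolute value less than $1$. So it is enough to treat $\xi_y(\varphi_{x_z})$, where
\[
\xi_y(g) = (-1)^{\Psi(\mg_yg)}\vartheta_y(g)^{\pm j}
\]
and the last factor is absent for $j = 0$.

\emph{Passing to cubes.} View $\mathcal{Z}_z$ as a subset of $X_T$. Split it according to the values of $\mg_y(\rho_\infty)$ and of $\mg_y(\rho_{y_a})$ for $a \in T$. There are $\exp(O(s7^s))$ parts. Let $\mathcal{Y}$ be one of them. We apply Cauchy--Schwarz once for each $a \in T$, which doubles $y_a$ and removes $\mathcal{Z}_a$. The $2^{s - 1}$-th power of the contribution of $\mathcal{Y}$ is then at most
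\begin{equation}
\label{eBoxNorm}
\EE_{y^0, y^1 \in X_T} 1_{\square \subseteq \mathcal{Y}} \Big|\EE_{p \in X_z} \xi(\varphi_p)\Big|, \qquad \square = \prod_{a \in T} \{y_a^0, y_a^1\}.
\end{equation}
Here $\xi$ is the product of the $\xi_y$ over the $2^{s - 1}$ vertices, conjugated at alternate vertices. Cubes with $y_a^0 = y_a^1$ for some $a$ contribute at most $\sum_{a \in T} |X_a|^{-1}$.

For any other cube in $\mathcal{Y}$, define $\mg_\square$ like $\mg_y$, but sending both $\sigma_{y_a^0}$ and $\sigma_{y_a^1}$ to $1 + \tau_a$. The component of $\mg_\square(g)$ with letter set $U$ is the sum of the corresponding components of $\mg_y(g)$ over all choices of $(y_a)_{a \in U \cap T}$. In particular the signs in $\xi$ multiply to $(-1)^{\Psi(\mg_\square g)}$.

We claim that $\mg_\square$ factors through $G$. By (\ref{eProduct}) we may ignore $\rho_2$, so only $\rho_\infty$ and the $\rho_{y_a^i}$ have to be checked. A component of $\mg_\square(\rho_\infty)$ that contains a letter of $T$ is a sum of an even number of equal terms. So is a component of $\mg_\square(\rho_{y_a^i})$ that contains $\tau_a$ and another letter of $T$. Linear terms vanish, and all words of $\mg_\square(\rho_{y_a^i}) - 1$ contain $\tau_a$. This leaves the letter set $\{a, 0\}$, whose component vanishes because $y_a^i \equiv 1 \bmod 4$. The claim follows.

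So $\xi$ is a function on $G$, and it does not depend on the lifts chosen in Proposition \ref{pExact}. Moreover there is an element $n$ of the Frattini subgroup of $G$ with
\begin{equation}
\label{eSign}
\xi(ng) = -\xi(g) \quad \text{for all } g \in G.
\end{equation}
If $j = 0$, take the iterated commutator with $\mg_\square(n) = 1 + \mathfrak{l}$. If $j = 1$, take $n = \sigma_{y^0}^2$.

\emph{Choosing the decomposition groups.} Conjugate the pairs $(\sigma_p, \varphi_p)$ at the odd primes by independent Haar random elements of $G$. The existence and the values of $\xi$ depend only on the choices at primes below $Y_z$. Given these choices, the $\xi(\varphi_p)$ with $p \in X_z$ are independent. Their means are $\xi^\natural(\mathrm{Frob}_p)$, where $\xi^\natural$ is the average of $\xi$ over conjugacy classes. By Hoeffding's inequality,
\[
\Big|\EE_{p \in X_z} \big(\xi(\varphi_p) - \xi^\natural(\mathrm{Frob}_p)\big)\Big| \leq |X_z|^{-1/3}
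\]
fails with probability $O(\exp(-|X_z|^{1/4}))$. For each interval there are at most $\exp((\log Y_z)^2)$ functions $\xi$ to consider. So there is a choice for which all these inequalities hold, and we fix it.

\emph{Summing over primes.} Write $\xi^\natural \cdot (1 + \chi_{-1})/2 = \sum_\varrho c_\varrho \operatorname{tr}\varrho$ with $\varrho$ irreducible. Then $|c_\varrho| \leq 1$. By (\ref{eSign}), every $\varrho$ that occurs is non-trivial on the Frattini subgroup. Finite $2$-groups are monomial, so the Artin $L$-function of each non-trivial irreducible representation is an entire Hecke $L$-function.

Assume (Z). All the $\varrho$ factor through a Galois $2$-extension $E/\Q$ of degree at most $\exp(7^{s + 2})$, whose finite ramified primes are among $2$ and the $y_a^i$. The zeros of their $L$-functions are zeros of $\zeta_E$. The explicit formula \cite[Chapter 5]{IK} gives
\[
\sum_{p \leq Y} \operatorname{tr}\varrho(\mathrm{Frob}_p) \ll Y^{1 - \delta}(\log Y)^2\big(\log|\mathrm{disc}\, E| + [E : \Q]\log Y\big).
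\]
Since $\log|\mathrm{disc}\, E| \ll [E : \Q]^2\log N$, we obtain $\EE_{p \in X_z} \xi^\natural(\mathrm{Frob}_p) \ll Y_z^{-\delta/2}$.

Now drop (Z), so that $\Psi$ is simple. Let $\mathcal{N} \subseteq G$ be the common kernel of $\chi_{-1}$ and the $\chi_{y_a^0y_a^1}$. It has index $2^s$. For $n \in \mathcal{N}$ we have $[U](\mg_\square n) = 0$ for all non-empty $U$, and therefore
\[
[U | b](\mg_\square(ng)) = [U | b](\mg_\square n) + [U | b](\mg_\square g).
\]
So $\xi$ transforms under $\mathcal{N}$ by a quadratic character, and every $\varrho$ that occurs is a constituent of the induced representation. There are at most $2^s$ of these. They have dimension at most $2^s$, and their images have exponent dividing $4$.

If $\dim\varrho = 1$, then $\varrho$ is a Dirichlet character of order $4$ and has no exceptional zero. Otherwise $\varrho$ is induced from an irreducible two-dimensional representation of a subgroup. The latter cuts out a field $E$ of degree $O(2^s)$ with $\log|\mathrm{disc}\, E| \leq 2^{O(s)}e^{0.3L}$. Every zero of $L(\cdot, \varrho)$ is a multiple zero of $\zeta_E$. The classical zero-free region of $\zeta_E$ contains at most one zero, which is simple \cite[Theorem 5.33]{IK}. So $L(\cdot, \varrho)$ has no zero there. In both cases the prime number theorem \cite[Theorem 5.13]{IK} saves $\exp(-2^{-O(s)}e^{0.35L})$. Hence $\EE_{p \in X_z} \xi^\natural(\mathrm{Frob}_p) \ll \exp(-e^{0.3L})$ if $\epsilon_0$ is small.

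In all cases (\ref{eBoxNorm}) is at most $\exp(-16^sL^{29})$. We take the $2^{s - 1}$-th root and sum over the parts $\mathcal{Y}$.
\end{proof}

Cells are sets $\mathcal{Z}$ of the kind allowed in Theorem \ref{tCancel}, and so are intersections of two cells.

\section{\texorpdfstring{Proof of Theorems \ref{tMain} and \ref{tSharp}}{Proof of Theorems 1.1 and 1.2}}
Let $t$ be the maximum of $1$ and the $t(\ell)$ with $\ell \mid f$. Define
\[
\Upsilon(Df^2) = \prod_{\ell \in P} \frac{1 + 2^{1 - t(\ell)}}{2}, \qquad c_f = f + 4^t\prod_{\ell \mid f} 2.
\]

\begin{theorem}
\label{tFixedf}
There is $c > 0$ such that, uniformly for odd $f \in \mathcal{E}$ with $f \leq \log N$,
\[
\EE_{D \in \mathcal{D}(N)} \big(1_{\mathcal{E}^-}(Df^2) - (1 - \alpha)\Upsilon(Df^2)\big) \ll c_f(\log N)^{-c}.
\]
Under \textup{(Z)} the right side may be replaced by $c_fL^{53}(\log N)^{-1/4}$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{tFixedf} implies Theorems \ref{tMain} and \ref{tSharp}]
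The case $f = 1$ gives the assertions about $\mathcal{D}$. The squares and the integers $Df^2$ with $f > \sqrt{\log N}$ make up a proportion $O((\log N)^{-1/2})$ of $\mathcal{E}(N)$. For the other $f$ we apply Theorem \ref{tFixedf} with $N/f^2$ in place of $N$. Writing $\ell = 1 + 2^{t(\ell)}i$, so that $4^{t(\ell)}/\ell^2 \leq i^{-2}$, we see that
\[
\sum_{f \leq \log N} \frac{c_f}{f^2} \ll L + \sum_{\ell \leq \log N} \frac{4^{t(\ell)}}{\ell^2} \ll L.
\]
It remains to find the mean of $\Upsilon$ on $\mathcal{E}(N)$. This function is multiplicative, and on prime powers it differs from $1$ only at even exponents. By the Selberg--Delange theorem its mean is, up to $O(1/\log N)$,
\[
\prod_{\ell \equiv 1 \bmod 4} \left(1 - \frac{1 - 2^{1 - t(\ell)}}{2}\Big(1 - \frac{1}{\ell}\Big)\sum_{i \geq 1} \ell^{-2i}\right) = \beta. \qedhere
\]
\end{proof}

\subsection{Random $2$-adic matrices}
Fix a box $X$. Let $\mathcal{M}$ be the group of $r \times (r + m)$ matrices $M$ over $\Z_2$ with $M\jj = 0$, equipped with Haar measure. Let $\gamma$ be the indicator function of the solubility of (\ref{eCriterion}), where $P^+$ is read off from $\bar{M}$.

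For a function $h$ on $\mathcal{M}$, let $h_k(M)$ be its mean on $M + 2^k\mathcal{M}$. We write $\EE h$ for $\EE_{x \in X} h(M(x))$. Let $n_j(M)$ be the number of elementary divisors of $M_0$ that are divisible by $2^j$, counting zeros. Thus $n_j \geq 1$ and $n_1 = \dim V$.

\begin{lemma}
\label{lHaar}
We have $\gamma_1 = (2^{n_1} - 1)^{-1}\prod_{\ell \in P^+} 2^{1 - t(\ell)}$. For $j \geq 2$ and $i \geq 1$, the proportion of any coset of $2\mathcal{M}$ on which $n_j > i$ is $O(2^{-(j - 1)i(i + 1)})$.
\end{lemma}

\begin{proof}
Put $n = n_1 - 1$ and delete the first column of $M_0$. Gaussian elimination turns what is left into the sum of an identity block and a block $2Q$, where $Q$ is a Haar random $(n + 1) \times n$ matrix. If $n_j > i$, then $Q$ kills a free submodule of rank $i$ in $(\Z/2^{j - 1})^n$. There are $O(2^{(j - 1)i(n - i)})$ of these, and each is killed with probability $2^{-(j - 1)i(n + 1)}$. This proves the second assertion.

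In particular, the left kernel of $M_0$ is almost surely generated by one primitive vector $\mathbf{u}$. The invertible matrices $Q$ with $\bar{Q}A = A$ preserve the measure on the lifts of $A$, and they act transitively on the non-zero vectors of its left kernel. So $\mathbf{u} \equiv \one \bmod 2$ with probability $(2^{n_1} - 1)^{-1}$. In that case the $\mathbf{u}^\top M\e_\ell$ with $\ell \in P^+$ are independent and uniform in $2\Z_2$.
\end{proof}

We have $\sum_{n \geq 0} \pi(n)/(2^{n + 1} - 1) = \sum_{n \geq 0} \pi(n + 1) = 1 - \alpha$. Proposition \ref{pRedei} therefore gives
\begin{equation}
\label{eMainTerm}
\EE\gamma_1 = (1 - \alpha)\Upsilon + O(2^{3r_0 - r}).
\end{equation}
By (\ref{eMean}) the error has mean $O(H^{7/4}(\log N)^{-1/4})$, which is acceptable in both parts of Theorem \ref{tFixedf}. By Proposition \ref{pCriterion} it remains to compare $\EE\gamma$ with $\EE\gamma_1$.

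We shall choose an integer $K = K(\bar{M}) \geq 1$ and a set $\mathcal{G} \subseteq \mathcal{M}$, defined by conditions on $\bar{M}$ and on $n_1, \dots, n_K$. These conditions will include
\begin{equation}
\label{eGood}
K > t, \qquad n_{K - t} = 1.
\end{equation}
On $\mathcal{G}$, the residue of $M$ modulo $2^K$ determines $\mathbf{u}$ modulo $2^t$ up to a unit. So both functions $h \in \{1_{\mathcal{G}}, \gamma 1_{\mathcal{G}}\}$ satisfy $h = h_K$, and
\begin{equation}
\label{eHybrid}
|\EE\gamma - \EE\gamma_1| \leq \EE\big(1 - (1_{\mathcal{G}})_1\big) + \sum_h \sum_{k \geq 1} |\EE(h_{k + 1} - h_k)|.
\end{equation}

\subsection{Characters}
The characters of $\mathcal{M}/2\mathcal{M}$ are given by matrices $C = (C_0 \mid C_1)$ over $\FF_2$, modulo the matrices $y\jj^\top$. Call a class \emph{symmetric} if it has a representative with $C_0$ symmetric, and in that case fix such a representative. For the other classes we take the representative with first column zero, and we put $\Gamma = C_0 + C_0^\top$. We lift $C$ to a matrix of zeros and ones. Then $h_{k + 1} - h_k = \sum_{C \neq 0} h_{k, C}$, where the sum is over the non-zero classes and
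\[
h_{k, C}(M) = \int_{\mathcal{M}} h(M + 2^kQ)(-1)^{\langle C, Q \rangle}\, dQ.
\]
There is a function $\Phi$ of $M$ modulo $2^k$, with $|\Phi| \leq 1$, such that
\begin{equation}
\label{eShape}
h_{k, C}(M) = \Phi(M)\exp\big(2\pi\sqrt{-1}\,\langle C, M \rangle/2^{k + 1}\big).
\end{equation}

\begin{lemma}
\label{lSupport}
Let $C$ be a non-zero class with $h_{k, C}(M) \neq 0$. Then $k < K(\bar{M})$, and the following hold.
\begin{enumerate}
\item[(a)] The rows of $C$ lie in $\tilde{W}$, the columns of $AC_0$ are equal, and $C_1 = \one\lambda^\top$ for some $\lambda$. For a given $\bar{M}$, at most $2^{n_1^2 + m}$ classes have these properties.
\item[(b)] Let $I$ be generic for $\bar{M}$. If $C$ is symmetric, there is $b \in I$ such that $w(C) := C_0\e_b$ lies in $W - \{0, \one\}$. Otherwise there are $b, b' \in I$ such that $w(C) := \Gamma(\e_b + \e_{b'})$ lies in $W - \{0, \one\}$.
\end{enumerate}
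\end{lemma}

\begin{proof}
The bound on $k$ follows from $h = h_K$. The function $h$ is invariant under $M \mapsto M + 2QM$ for all square matrices $Q$, and under $M \mapsto M + 2M_0Q$ for all $Q \in \mathcal{M}$. These maps are linear automorphisms of $\mathcal{M}$, so $h_{k + 1}$ is invariant too. When $2^{k - 1}$ divides $Q$, they act on $M + 2^k\mathcal{M}$ by translations modulo $2^{k + 1}$. It follows that $\bar{M}C^\top = 0$ and that $AC = y\jj^\top$ for some $y$. If the first column of $C$ is zero, then $y = 0$ and the columns of $C$ lie in $V$.

The function $1_{\mathcal{G}}$ does not see $M_1$ beyond its reduction. The function $\gamma 1_{\mathcal{G}}$ vanishes unless $\mathbf{u} \equiv \one$. For fixed $M_0$, it is then unchanged when we add $2^kq$ to a column of $M_1$, provided that $\mathbf{u}^\top q = 0$. Such $q$ reduce to all vectors of even weight. Integrating first over $M_1$, we get $C_1 = \one\lambda^\top$. Two matrices with first column zero and the same $\lambda$ differ by an element of $V \otimes V$. This proves (a).

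By genericity, vectors of $\tilde{W}$ that agree on $I$ are equal, and a vector of $W$ that is constant on $I$ is constant. Suppose that $C$ is symmetric and that all $C_0\e_b$ with $b \in I$ are constant vectors. Then all rows of $C$ are equal. By symmetry they lie in $\{0, \jj\}$, so the class is zero.

Suppose instead that $C$ is not symmetric and that all $\Gamma(\e_b + \e_{b'})$ with $b, b' \in I$ are constant vectors. The rows of $\Gamma$ lie in $W$, so the sum of any two of them is a constant vector. Hence $\Gamma = y\one^\top + \one y^\top$ for some $y$. But then $C_0 + y\one^\top$ is symmetric, a contradiction.
\end{proof}

We shall vary $s = k + 2$ primes if $C$ is not symmetric, and $s = k + 1$ primes if it is. In the first case, (\ref{eShape}), (\ref{eTop}) and Lemma \ref{lTranspose} show that on each cell
\begin{equation}
\label{eNonSym}
h_{k, C}(M) = \text{constant} \cdot (-1)^{\sum_{a > b} \Gamma_{ab}\mu_{ab}}.
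\end{equation}
In the second case, Theorem \ref{tSymmetric} shows that on each cell
\begin{equation}
\label{eSym}
h_{k, C}(M) = (\text{function of } \mu) \cdot (-1)^{\sum_{a > b} C_{ab}\nu_{ab} + \sum_a C_{aa}\omega_a}.
\end{equation}
In both formulas the first factor has absolute value at most $1$.

\subsection{The exponent $1/4$}
\begin{proof}[Proof of Theorem \ref{tFixedf} under \textup{(Z)}]
Let $I_k$ be the set of $a$ with $\log Y_a \geq 16^{k + 2}L^{30}$. Let $K$ be the least $k \geq 1$ for which $I_k$ is not generic or $|I_k| < k + 2$. Define $\mathcal{G}$ by (\ref{eGood}) alone. Lemma \ref{lHaar} and Proposition \ref{pRedei} give
\[
\EE\big(1 - (1_{\mathcal{G}})_1\big) \ll \EE\, 4^{t - K} \ll 4^t2^mL^2\sum_{k \leq 10L} 4^{-k} \cdot 2^{k + r_0 - |I_k|}.
\]
By (\ref{eMean}), the mean of $2^{r_0 - |I_k|}$ over $\mathcal{D}(N)$ is
\[
\ll H^{1/2}(16^kH)^{1/4}(\log N)^{-1/4} \ll 2^kH(\log N)^{-1/4}.
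\]
So the first term of (\ref{eHybrid}) has mean $O(c_fL^{33}(\log N)^{-1/4})$.

Now take $k$ and a non-zero class $C$ such that $h_{k, C}$ is not identically zero. Then $|I_k| \geq k + 2$ and Lemma \ref{lSupport}(b) applies to $I_k$. The vector $w(C)$ takes both values on $I_k$, even after $b$ and $b'$ are removed. We choose $S \subseteq I_k$, depending only on $k$ and $C$, as follows.
\begin{itemize}
\item Suppose that $C$ is not symmetric. If $k \geq 2$, let $S$ contain $b, b'$ and two further indices at which $w(C)$ takes different values. If $k = 1$, let $S = \{a, b, b'\}$ with $w(C)_a \neq \Gamma_{bb'}$. Then Theorem \ref{tCyclic}(ii) or (iii) applies to (\ref{eNonSym}).
\item Suppose that $C$ is symmetric and $k \geq 2$. Let $S$ contain $b$ and two further indices at which $w(C)$ takes different values. By Theorem \ref{tSpin} we can absorb the $\omega_a$ in the first factor of (\ref{eSym}). Expand this factor in characters of $(\mu_{ab})_{a > b}$. Theorem \ref{tCyclic}(i) applies to each term.
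\item Suppose that $C$ is symmetric and $k = 1$. Let $S = \{a, b\}$ with $C_{ab} \neq C_{bb}$, and rename its elements $b < z$. By Theorem \ref{tSpin}, the exponent in (\ref{eSym}) may be replaced by $(C_{zb} + C_{zz})\nu_{zb} + (C_{bb} + C_{zz})\eta$. The two coefficients are not both zero. Expand the first factor in characters of $\mu_{zb}$. If $\eta$ does not occur, then each top form is non-degenerate, as we see from $\mathfrak{l} = [\tau_0, \tau_b]$.
\end{itemize}
We fix the coordinates outside $S$ and apply Theorem \ref{tCancel} to each term on each cell. The number of cells and terms is $\exp(O(7^sL^2))$, so $\EE h_{k, C} \ll \exp(-L^{20})$. There are $\exp(O(L^2))$ pairs $(k, C)$. Hence the second term of (\ref{eHybrid}) is negligible.
\end{proof}

\subsection{Finishing the proof}
Without (Z) we can only use simple top forms, which correspond to the row $z$ of $M$. We therefore compare two integers with the same primes in $S$, and arrange that the contributions of the block $T \times T$ cancel.

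\begin{proof}[Proof of Theorem \ref{tFixedf} without \textup{(Z)}]
Let $I$, $Z$ and $J$ be the sets of $a > 1$ for which $L^{-1}\log\log Y_a$ lies in $(0.2, 0.3]$, $(0.7, 0.8]$ and $(0.8, 0.9]$ respectively. By (\ref{eMean}) we may assume that each has at least $L/40$ elements. Put $K = \lfloor \epsilon L \rfloor$, where $\epsilon > 0$ is a small absolute constant. Below, the constants implied in $O(K)$ do not depend on $\epsilon$.

Define $\mathcal{G}$ by (\ref{eGood}), by the genericity of $I$ and $J$, and by
\[
n_j \leq 2 + \sqrt{K/j} \quad \text{for all } j \leq K.
\]
Lemma \ref{lHaar}, Proposition \ref{pRedei} and (\ref{eMean}) show that the first term of (\ref{eHybrid}) has mean $O(c_f(\log N)^{-c})$ for some $c = c(\epsilon) > 0$. Since $|Z| \geq L/40$, it is now enough to prove that
\begin{equation}
\label{eGoal}
|\EE(h_{k + 1} - h_k)| \leq e^{O(K)}2^{-|Z|/2} \quad \text{for } 1 \leq k < K.
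\end{equation}

\emph{Types.} Take a non-zero class $C$ such that $h_{k, C}$ is not identically zero. Choose $b$, or $b$ and $b'$, in $I$ by Lemma \ref{lSupport}(b). Add the least other elements of $I$ to get a set $T$, of size $k$ if $C$ is symmetric and of size $k + 1$ otherwise. There are $O(L^2)$ possibilities for $T$, and $T \cup \{z\}$ is admissible for all $z \in Z$.

Let $\mathcal{T}$ be the group of matrices $2^{|T| - 1}Q$, where $Q \in \mathcal{M}$ is supported on $T \times (T \cup \{1\})$ and has even diagonal. It lies in $2\mathcal{M} \cap 2^{k - 1}\mathcal{M}$. Decompose $h_{k, C} = \sum_\theta h_{k, C, \theta}$, where $h_{k, C, \theta}$ transforms by the character $\theta$ under translation by $\mathcal{T}$. Each summand again has the shape (\ref{eShape}). Where it is non-zero, $\bar{M}$ is the reduction of an element of $\mathcal{G}$, and the conclusions of Lemma \ref{lSupport} hold. The \emph{type} of the summand consists of $T$, $\theta$ and the $T \times (T \cup \{1\})$ block of $C$.

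We claim that only $e^{O(K)}$ types occur. This is clear for $k \leq 2$. Let $k \geq 3$, and take a coset $M + 2^{k - 1}\mathcal{M}$ with $M \in \mathcal{G}$. Expand $h_{k + 1}$ on this coset in characters. These are given by matrices $\Theta$ over $\Z/4$ with first column zero.

On this coset the invariance under $M \mapsto M + 4M_0Q$ is invariance under a translation modulo $2^{k + 1}$. The column span of $M_0$ contains $2^{k - 3}$ times a direct summand of corank $n_{k - 2}$. So the columns of any $\Theta$ that occurs lie in a free $\Z/4$-module of rank $n_{k - 2}$. As $n_{k - 2}|T| \ll K$, there are only $e^{O(K)}$ possibilities for the $T \times T$ block of $\Theta$, over all cosets. This block and the $T \times \{1\}$ block of $C$ determine the type. The claim follows.

Fix a type, and let $\Omega(x)$ be the sum of the $h_{k, C, \theta}(M(x))$ of this type. By Lemma \ref{lSupport}(a), at most $e^{O(K)}$ terms are non-zero at any $x$. Let $x'$ be obtained from $x$ by resampling the coordinates in $J$. By Cauchy--Schwarz,
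\begin{equation}
\label{eSecond}
|\EE_x \Omega(x)|^2 \leq \sum_{C, C'} \EE_{x, x'}\, h_{k, C, \theta}(M(x))\, \overline{h_{k, C', \theta}(M(x'))}.
\end{equation}
For $z \in Z$ and $b \in T$, put $d_{zb} = C_{zb} + C'_{zb}$ in the symmetric case and $d_{zb} = \Gamma_{zb} + \Gamma'_{zb}$ in the other case, both in $\FF_2$. In the symmetric case we say that $(C, C')$ \emph{collides} if all $d_{zb}$ vanish. In the other case we say so if $d_{zb}$ is independent of $b$ for each $z$.

\emph{Pairs that collide.} Suppose that such a pair gives a non-zero term at $(x, x')$. Then $w(C') \in W(x')$ is not constant on $J$, and it agrees on $Z$ with a vector of $W(x)$. Moreover $|W(x)| \leq e^{O(K)}$. Given $\bar{M}(x)$, this leaves $e^{O(K)}2^{r - |Z|}$ candidates for the corresponding vector of $\tilde{W}(x')$.

For each candidate, the spanning tree in the proof of Proposition \ref{pRedei}(b) can be chosen with all its edges meeting $J$. In the model of Lemma \ref{lLegendre}, the candidate therefore lies in $\tilde{W}(x')$ with probability at most $2^{1 - r}$. So the colliding pairs contribute at most $e^{O(K)}2^{-|Z|}$ to (\ref{eSecond}).

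\emph{Pairs that do not collide.} Choose $z \in Z$ at which the condition fails and put $S = T \cup \{z\}$. Fix the coordinates of $x$ and $x'$ outside $S$. We work on the intersection of a cell for $x$ with a cell for $x'$. The quantities $\mu$, $\nu$, $\omega_a$ and $(A\mu)_{aa}$ are the same for $x$ and $x'$.

Suppose that the classes are not symmetric. The matrices $\Gamma$ and $\Gamma'$ agree on $T \times T$. By (\ref{eNonSym}), the term in (\ref{eSecond}) is a constant times
\[
(-1)^{\sum_{b \in T} d_{zb}\mu_{zb}}.
\]
This comes from a simple top form. Choose $b, b'$ with $d_{zb} \neq d_{zb'}$, and form $\mathfrak{l}$ by bracketing $[\tau_b, \tau_{b'}]$ successively with the other letters of $T$. The letters that end an odd number of words of $\mathfrak{l}$ are $\tau_b$ and $\tau_{b'}$. So the form is non-degenerate.

Suppose that the classes are symmetric. Let $Q \in \mathcal{T}$ be the matrix whose $T \times T$ block is that of $2^{k - 1}\mu$, with $\mu$ lifted to zeros and ones. Then
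\[
h_{k, C, \theta}(M) = \theta(Q)\, \Phi(M - Q)\exp\big(2\pi\sqrt{-1}\,(\langle C, M \rangle - \langle C, Q \rangle)/2^{k + 1}\big).
\]
An element of $\mathcal{M}$ is determined by its columns other than the first. So (\ref{eTop}) and Lemma \ref{lTranspose} show that $M - Q$ modulo $2^k$ is a function of $(\mu_{zb})_{b \in T}$ on the cell.

We evaluate $\langle C, M \rangle$ by Theorem \ref{tSymmetric}. The terms with all indices in $T$ depend only on the type and on the primes in $S$. The same is true of $\theta(Q)$ and $\langle C, Q \rangle$. All of these cancel in (\ref{eSecond}). What remains is a function of $(\mu_{zb})_{b \in T}$, bounded by $1$, times
\[
(-1)^{\sum_{b \in T} d_{zb}\nu_{zb} + (C_{zz} + C'_{zz})\omega_z}.
\]
By Theorem \ref{tSpin} we can absorb $\omega_z$ in that function if $k \geq 2$, and replace it by $\eta + \nu_{zb}$ if $k = 1$. Expanding the function in characters gives simple top forms. If $\eta$ does not occur, they are non-degenerate. Indeed, choose $b$ with $d_{zb} = 1$, and bracket $[\tau_0, \tau_b]$ successively with the other letters of $T$.

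So Theorem \ref{tCancel} applies in every case, and each pair that does not collide contributes $O(\exp(-L^{20}))$ to (\ref{eSecond}). There are $\exp(O(L^2))$ pairs. Hence $|\EE_x \Omega(x)| \leq e^{O(K)}2^{-|Z|/2}$. Summing over the types gives (\ref{eGoal}).
\end{proof}

\end{document}
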